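\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[Maximal entropy for the stadium]{Anisotropic spaces and the measure of maximal entropy of the Bunimovich stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The billiard map of every Bunimovich stadium has a unique measure of maximal entropy, and this measure is Bernoulli. We describe it by a symbolic model whose transfer operator has a spectral gap on an anisotropic Banach space of distributions. It follows that its correlations decay exponentially for H\"older observables, unlike those of the Liouville measure. We also count regular periodic orbits with an exponentially small relative error.
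\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Among the invariant probabilities of a chaotic map, the {\it measures of maximal entropy} are the ones that govern the growth and distribution of periodic orbits. A mixing uniformly hyperbolic diffeomorphism has exactly one, and it mixes exponentially fast (see Bowen \cite{Bo}). Buzzi, Crovisier and Sarig \cite{BCS1,BCS2} extended this to $C^\infty$ surface diffeomorphisms with positive entropy. See Liao and Tong \cite{LT} for periodic orbits in that setting, and Buzzi \cite{Bz2} for piecewise affine surface homeomorphisms.

Billiards are harder because of their singularities. Here much of the progress has come from transfer operators on {\it anisotropic spaces}, which go back to Blank, Keller and Liverani \cite{BKL}. With such spaces Baladi and Demers \cite{BD} obtained a unique measure of maximal entropy for finite horizon Sinai billiards, under a sparse recurrence condition. Under a stronger condition Demers and Korepanov \cite{DK} proved polynomial mixing. Climenhaga and Day \cite{CD} recently proved existence and uniqueness without sparse recurrence. See also Carrand \cite{Ca} and the survey by Demers and Liverani \cite{DL}. All these billiards are dispersing and uniformly hyperbolic.

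The {\it stadium} of Bunimovich \cite{Bu} is neither. An orbit can bounce between its flat walls, or slide along its caps, for an arbitrarily long time. Correlations of the Liouville measure are $O(1/n)$ (Chernov and Zhang \cite{CZ}) and in general not summable (B\'alint and Gou\"ezel \cite{BG}). Much less is known about maximal entropy. Symbolic codings were studied by Biham and Kvale \cite{BK} and by B\"acker and Chernov \cite{BC}. Misiurewicz and Zhang \cite{MZ} bounded the topological entropy from below, and \v{C}in\v{c} and Troubetzkoy \cite{CT} from above. The Markov partitions of Lima and Matheus \cite{LM} give a lower bound for the number of periodic orbits, provided that an adapted measure of maximal entropy exists.

To our knowledge it has remained open whether the stadium has a measure of maximal entropy, and whether such a measure is unique. Climenhaga and Day \cite[Section 1]{CD} name the stadium as a case they hope can eventually be reached, and they note that anisotropic spaces have not been developed for it.

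{\it We prove existence, uniqueness and exponential mixing for every stadium.} For the spectral gap, which gives the mixing rate, we follow an idea of Marra and Smania \cite{MS}: an anisotropic space needs no smooth structure, only a product of a past and a future. They take sums of products of a stable and an unstable atom on the full shift, and estimate the transfer operator on one atom at a time. The shift of the stadium is not a product, and most of our work consists in finding inside it a product that carries all measures of large entropy. The main observation is that a singular curve is one-dimensional. The number of pairs (past, future) that meet on it is therefore bounded by a {\it sum} and not by a product. No distortion estimate, growth lemma or complexity bound is needed.

We borrow several other ideas. The principle that constraints of small entropy lead to a Markov structure is due to Hofbauer \cite{Ho} and Buzzi \cite{Bz1}. Our two orders are a global form of the invariant cones of Wojtkowski \cite{Wo}. The quadrilaterals of Section \ref{connect} come from \cite{BCS1}, and exponential weights on a tower come from Young \cite{Yo}.

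\section{The stadium and its symbolic dynamics}

\subsection{The billiard map}
Fix $\ell>0$. The stadium $Q$ is the set of points at distance at most $1$ from $[-\ell,\ell]\times\{0\}$. Its boundary consists of two open half circles (the {\it caps}), two open segments (the {\it walls}) and four {\it junctions}. Let $M=\partial Q\times(-\pi/2,\pi/2)$, where the second coordinate $\varphi$ is the angle from the inner normal to the outgoing velocity. We give $M$ the product metric $d$ and write $C^\gamma(M)$ for the $\gamma$-H\"older functions. Since $Q$ is convex and $\partial Q$ is $C^1$, the billiard map $T$ is a homeomorphism of the open annulus $M$. We need one result about its dynamics.

\begin{thm}[Bunimovich \cite{Bu}, see also {\cite[Chapter 8]{CM}}]\label{bun}
The Liouville probability $\mu_0$, which has density proportional to $\cos\varphi$, is $T$-invariant and mixing, and it has positive entropy.
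\end{thm}

The vertical orbits of period two are called {\it bouncing}. An orbit is {\it regular} if it is not bouncing and never hits a junction. The walls preserve the horizontal velocity, so a regular orbit visits the caps infinitely often in the past and in the future.

\subsection{Two orders}
Parametrize the caps by $\pm(\ell+\cos\alpha,\sin\alpha)$, with $|\alpha|<\pi/2$. The collisions with the caps form a set $R\subset M$ made of two open squares with coordinates $z=(\alpha,\varphi)$. For points in the same square put
\begin{align*}
z\le \tilde z &\iff \alpha\le\tilde\alpha \text{ and } \varphi\le\tilde\varphi,\\
z\preceq \tilde z &\iff \alpha\le\tilde\alpha \text{ and } \varphi\ge\tilde\varphi,
\end{align*}
and $\rho(z,\tilde z)=|\alpha-\tilde\alpha|+|\sin\varphi-\sin\tilde\varphi|<6$. {\it Any two points of a square are comparable for at least one of these orders.}

Let $\square(z,\tilde z)$ be the closed rectangle with opposite corners $z,\tilde z$ and sides parallel to the axes. A subset of a square is {\it $\le$-convex} if it contains $\square(z,\tilde z)$ whenever it contains two points $z\le\tilde z$. A map is {\it $\le$-monotone} if it preserves $\le$ or reverses it. The same words are used for $\preceq$. A {\it chain} is a set totally ordered by $\le$.

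\subsection{The return map to the caps}
Let $\Dom F$ be the set of $z\in R$ whose orbit returns to $R$ before hitting a junction. On this set let $F=T^\tau$ be the first return map. Denote the connected components of $\Dom F$ by $D_a$, $a\in\mathcal A$, and let $E_a=F(D_a)$. The letter $a$ is a {\it slide} if $D_a$ and $E_a$ lie in the same square, and a {\it transit} otherwise.

A set $\Gamma\subset D_a$ is {\it neutral} if it is totally ordered by $\preceq$ and $F\colon(\Gamma,\preceq)\to(R,\le)$ preserves or reverses the order. The next proposition contains all the geometry that we use. Its proof is a computation, given in the Appendix.

\begin{prop}\label{geo}
There are $\kappa,C>0$ such that the following holds.
\begin{itemize}
\item[A.] $F\colon D_a\to E_a$ is a homeomorphism between open sets, and $\tau$ has a constant value $\tau(a)$ on $D_a$. At most six letters have any given value of $\tau$. There are four slides. Consecutive slides of an orbit are equal, and there are never infinitely many of them in a row.
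\item[B.] $D_a$ is $\le$-convex and $F$ is $\le$-monotone on it. $E_a$ is $\preceq$-convex and $F^{-1}$ is $\preceq$-monotone on it.
\item[C.] If $z\le\tilde z$ lie in $D_a$ then $\rho(Fz,F\tilde z)\ge\rho(z,\tilde z)$. For a transit, $\rho(Fz,F\tilde z)\ge(1+\kappa)\rho(z,\tilde z)$. The same holds for $F^{-1}$ and points $z\preceq\tilde z$ of $E_a$.
\item[D.] Every finite subset of $D_a$ lies in a compact set $K\subset D_a$ whose boundary is covered by at most eight neutral sets.
\item[E.] A chain has only countably many points whose forward orbit hits a junction. Only countably many orbits have two collisions at junctions.
\item[F.] Let $z,\tilde z\in D_a$. Suppose that $z$ is regular and that the orbit of $Fz$ begins with exactly $m$ slides. Then for $0\le j<\tau(a)$
$$d(T^jz,T^j\tilde z)\le C\tau(a)(m+1)^2\rho(z,\tilde z)^{1/2}.$$
\end{itemize}
\end{prop}

\subsection{Words and cells}
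A word $w=a_0\dots a_{m-1}$ has {\it length} $|w|=m$, {\it duration} $\tau(w)=\sum_k\tau(a_k)\ge|w|$, and {\it cells}
$$D_w=\{z\colon F^kz\in D_{a_k}\text{ for }0\le k<m\},\qquad E_w=F^m(D_w).$$
It is {\it admissible} if $D_w\ne\emptyset$. So $uv$ is admissible exactly when $E_u\cap D_v\neq\emptyset$. Let $\W$ be the set of admissible words and $\W_m$ the set of those of length $m$. The cells $D_w$, $w\in\W_m$, are pairwise disjoint, and so are the cells $E_w$.

By induction, $D_w$ is open and $\le$-convex and $F^m$ is $\le$-monotone on it. Likewise $E_w$ is open and $\preceq$-convex and $F^{-m}$ is $\preceq$-monotone on it. Apply Proposition \ref{geo}.C forward to $\le$-comparable pairs and backward to $\preceq$-comparable pairs. This gives
\begin{equation}\label{diam}
\operatorname{diam}_\rho(E_u\cap D_v)\le 6(1+\kappa)^{-n}\quad\text{if $u$ and $v$ both contain $n$ transits.}
\end{equation}

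Let $\Sigma\subset\mathcal A^{\mathbb Z}$ be the set of sequences all of whose finite subwords are admissible, and let $\sigma$ be the shift. A regular point of $R$ has an {\it itinerary} in $\Sigma$, and by (\ref{diam}) the itinerary determines the point. We write $x_{[i,j)}=x_i\dots x_{j-1}$. When $x$ is understood, the cells of this word are denoted by $D_{[i,j)}$ and $E_{[i,j)}$.

\subsection{Entropy}
The growth rate of the number of itineraries is
$$h=\limsup_n\frac1n\log\#\{w\in\W\colon\tau(w)=n\}.$$
It is the abscissa of convergence of $\sum_mZ_m(t)$, where $Z_m(t)=\sum_{w\in\W_m}e^{-t\tau(w)}$. For $t>0$ we have $Z_m(t)\le Z_1(t)^m\le(6/(e^t-1))^m$, so $h\le\log7$.

Let $\mathcal E$ be the set of ergodic $\sigma$-invariant probabilities $\nu$ on $\Sigma$ with $\int\tau(x_0)\,d\nu<\infty$, and put $H(\nu)=h_\nu(\sigma)/\int\tau(x_0)\,d\nu$. An ergodic $T$-invariant probability with positive entropy has no atoms. By Proposition \ref{geo}.E and Poincar\'e recurrence it is carried by regular orbits. By the formulas of Kac and Abramov it induces some $\nu\in\mathcal E$, which determines it, and its entropy is $H(\nu)$. Conversely, every $\nu\in\mathcal E$ that is carried by itineraries of regular points is induced by an ergodic $T$-invariant probability with entropy $H(\nu)$.

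\begin{lemma}\label{ent}
The following holds.
\begin{itemize}
\item[A.] Let $\nu\in\mathcal E$ and $0<t<H(\nu)$. Let $\mathcal T_N\subset\W_{2N+1}$ satisfy $\sum_N\sum_{w\in\mathcal T_N}e^{-t\tau(w)}<\infty$. Then for $\nu$-almost every $x$ we have $x_{[-N,N]}\in\mathcal T_N$ for only finitely many $N$.
\item[B.] $h=\max_{\nu\in\mathcal E}H(\nu)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The partition according to $x_0$ has finite entropy, because $\tau$ is integrable and takes each value on at most six letters. Apply the theorems of Shannon--McMillan--Breiman and Birkhoff on the intervals $[-N,N]$. For almost every $x$ and all large $N$, the cylinder of $w=x_{[-N,N]}$ has measure at most $e^{-t\tau(w)}$. The cylinders with this property and with $w\in\bigcup_N\mathcal T_N$ have summable measures. So A follows from the Borel--Cantelli lemma.

Taking $\mathcal T_N=\W_{2N+1}$ shows that $H(\nu)\le h$. Theorem \ref{bun} then gives $h>0$. Now encode each letter $a$ injectively by a symbol in $\{1,\dots,6\}$ followed by $\tau(a)-1$ zeros. The encoded sequences of $\Sigma$ generate a compact subshift on seven symbols. Every admissible word occurs in $\Sigma$, since regular points are dense. So this subshift has topological entropy at least $h$, and it carries an ergodic measure with entropy at least $h$. Almost every sequence for that measure has infinitely many nonzero symbols in both directions, and therefore decodes to an element of $\Sigma$. Inducing on the nonzero symbols we get $\nu\in\mathcal E$ with $H(\nu)\ge h$.
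\end{proof}

\section{Main results: Uniqueness, Spectral gap and Periodic orbits}

All the results hold for every $\ell>0$.

\begin{mainthm}[Measure of Maximal Entropy]\label{main1}
Every $T$-invariant Borel probability on $M$ has entropy at most $h$. Exactly one of them, $\mu$, has entropy $h$. The system $(T,\mu)$ is Bernoulli.
\end{mainthm}

\begin{mainthm}[Spectral Gap]\label{main2}
Let $\gamma\in(0,1]$. There are
\begin{itemize}
\item[i.] a product $I=I^-\times I^+$ of sequence spaces, and a homeomorphism $\hat T$ of $I$ that preserves a product probability $m_-\times m_+$,
\item[ii.] a continuous injection $\pi\colon I\to M$ with $\pi\circ\hat T=T\circ\pi$ and $\pi_*(m_-\times m_+)=\mu$,
\item[iii.] a Banach space $B=B^-\otimes B^+$ of distributions on $I$,
\end{itemize}
and constants $C>0$ and $\eta\in(0,1)$ with the following properties.
\begin{itemize}
\item[A.] The push-forward by $\hat T$ is a bounded operator $\LL$ on $B$, and
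$$\|\LL^n\psi-\langle\psi,1\rangle\, m_-\times m_+\|_B\le C\eta^n\|\psi\|_B.$$
\item[B.] For $f\in C^\gamma(M)$ and every Borel probability $\nu$ on $I^-$, the measure $(f\circ\pi)\,(\nu\times m_+)$ belongs to $B$ and has norm at most $C\|f\|_{C^\gamma}$.
\item[C.] For $g\in C^\gamma(M)$ and $\psi\in B$ we have $|\langle\psi,g\circ\pi\rangle|\le C\|g\|_{C^\gamma}\|\psi\|_B$.
\end{itemize}
\end{mainthm}

The model is built in Section \ref{model} and the space $B$ in Section \ref{banach}.

\begin{mainthm}[Exponential Decay of Correlations]\label{main3}
For every $\gamma\in(0,1]$ there are $C>0$ and $\eta\in(0,1)$ such that for all $f,g\in C^\gamma(M)$ and $n\ge0$
$$\Big|\int f\cdot g\circ T^n\,d\mu-\int f\,d\mu\int g\,d\mu\Big|\le C\eta^n\|f\|_{C^\gamma}\|g\|_{C^\gamma}.$$
In the first two integrals one may replace $\mu$ by $\pi_*(\nu\times m_+)$, for any Borel probability $\nu$ on $I^-$.
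\end{mainthm}

\begin{mainthm}[Periodic Orbits]\label{main4}
Let $\Per_n$ be the set of fixed points of $T^n$ with a regular orbit. There is $h'<h$ such that
$$\#\Per_n=e^{hn}+O(e^{h'n}).$$
The uniform probabilities on $\Per_n$ converge weakly to $\mu$.
\end{mainthm}

The bouncing orbits have to be left out of Theorem \ref{main4}, as there is a continuum of them. We do not count the periodic orbits through a junction either.

\subsection{Why do the bouncing orbits not slow down the mixing?}
The following remark is only a motivation. The Liouville measure of a flight with $k$ collisions on the walls is polynomially small in $k$. The measure of maximal entropy weighs a flight by its number of possible continuations. A long flight spends $k$ collisions without making any choice, so its weight is about $e^{-hk}$. Long slides are penalized in the same way. The real difficulty comes from the junctions, which may forbid arbitrarily long words.

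\section{Convex sets for the two orders}

\begin{lemma}\label{conn}
The following holds.
\begin{itemize}
\item[A.] Let $X$ be connected and convex for one of the two orders, and let $y,z\in X$. Then $X\cap\square(y,z)$ is connected.
\item[B.] All the sets $D_w$, $E_w$ and $E_u\cap D_v$ are connected.
\end{itemize}
\end{lemma}

\begin{proof}
Say that $X$ is $\le$-convex. If $y,z$ are $\le$-comparable then $\square(y,z)\subset X$. So assume that they are $\preceq$-comparable. Let $r(x)$ be the coordinatewise median of $x,y,z$. The map $r$ is a continuous retraction onto $\square(y,z)$, so it suffices to show that $r(X)\subset X$. Let $x\in X$. We have $r(x)\in\square(x,y)\cap\square(x,z)$. Hence $r(x)\in X$ if $x$ is $\le$-comparable to $y$ or to $z$. Otherwise $x,y,z$ are totally ordered by $\preceq$, and $r(x)$ is one of these three points. This proves A.

Now let $D$ be $\le$-convex and $E$ be $\preceq$-convex, both connected. If $y,z\in D\cap E$ then $\square(y,z)$ lies in $D$ or in $E$. By A the set $D\cap E\cap\square(y,z)$ is connected. So $D\cap E$ is connected. Since $D_{av}=F^{-1}(E_a\cap D_v)$, we get B by induction.
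\end{proof}

The next lemma says that a strip running across $E$ must meet a strip running across $D$.

\begin{lemma}\label{meet}
In one square, let $D'\subset D$ be $\le$-convex and let $E'\subset E$ be $\preceq$-convex, with $D'$ and $E'$ open and connected. Suppose that
\begin{itemize}
\item[i.] there are $y^-\preceq y\preceq y^+$ with $y\in E$ and $y^\pm\in D'\setminus E$,
\item[ii.] there are $z^-\le z\le z^+$ with $z\in D$ and $z^\pm\in E'\setminus D$.
\end{itemize}
Then $D'\cap E'\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $U^+$ be the set of points that are $\ge$ some point of $D'$, and $U^-$ the set of points that are $\le$ some point of $D'$. These sets are open and $U^+\cap U^-=D'$.

We claim that $E\subset U^+\cup U^-$. If $x\in E$ is in neither set, then $D'$ lies in the union of the two open quadrants of points that are not $\le$-comparable to $x$. Being connected, it lies in one of them. Then $x\preceq y^-\preceq y$ or $y\preceq y^+\preceq x$. So $y^-$ or $y^+$ belongs to $E$, which is false.

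Since $D$ is $\le$-convex we have $z^-\notin U^+$ and $z^+\notin U^-$. So the connected set $E'$ is covered by $U^+$ and $U^-$ and meets both. It therefore meets their intersection.
\end{proof}

\section{Bad words are rare}

The function $\Phi(t)=\lim_m\frac1m\log Z_m(t)$ is convex on $(0,\infty)$. It is finite, since the horizontal orbit of period two gives $Z_m(t)\ge e^{-tm}$. So it is continuous. As $\Phi(t)\le0$ for $t>h$, we can {\it fix for the rest of this work} a number $s\in(0,h)$ with $\Phi(s)<s/32$. Define the {\it weight} of a set of words by
$$\wt(\mathcal S)=\sum_{w\in\mathcal S}e^{-s\tau(w)}.$$
Then $Z_m:=\wt(\W_m)\le C_0e^{sm/32}$ for $m\geq 0$, where $Z_0=1$.

We use the following remark several times. Consider a set of words $uv$, with $u,v\in\W_m$, in which $u$ determines $v$, or in which $v$ determines $u$. Its weight is at most $Z_me^{-sm}$.

\begin{defi}
An admissible word $uav$, with $a\in\mathcal A$ and $|u|=|v|=m$, is {\bf singular} of radius $m$ if $E_u\cap D_{av}$ is not contained in a compact subset of $D_a$. The {\bf window} of radius $m$ at $k$ in a sequence $x$ is the word $x_{[k-m,k+m]}$.
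\end{defi}

If a window is singular, then so are all the smaller windows with the same center.

\begin{prop}\label{sing}
The singular words of radius $m$ have weight at most $16Z_1Z_me^{-sm}$.
\end{prop}

\begin{proof}
Fix $a$ and a finite set of singular words $uav$ of radius $m$. By Proposition \ref{geo}.D there is a compact $K\subset D_a$ that meets each of the sets $E_u\cap D_{av}$ and whose boundary is covered by eight neutral sets. The sets $E_u\cap D_{av}$ are connected and are not contained in $K$. So each of them meets one of these neutral sets.

Fix such a neutral set $\Gamma$. Call $u$ and $v$ {\it partners} if $uav$ is one of our words and there is a point $z(u,v)\in\Gamma\cap E_u\cap D_{av}$. By convexity and neutrality, the sets $\Gamma\cap E_u$ are disjoint intervals of the totally ordered set $\Gamma$, and so are the sets $\Gamma\cap D_{av}$. This orders the words $u$ that have a partner, and also the words $v$.

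Let $u$ and $v$ be partners. Suppose that $u$ has a partner $v'<v$ and that $v$ has a partner $u'<u$. Then $z(u,v')$ comes both before and after $z(u',v)$, which is impossible. So $v$ is the first partner of $u$, or $u$ is the first partner of $v$. By the remark above, $\Gamma$ accounts for a weight of at most $2e^{-s\tau(a)}Z_me^{-sm}$. Now sum over the eight neutral sets, take the supremum over finite sets of words, and sum over $a$.
\end{proof}

\begin{defi}
An admissible word $uv$ with $|u|=|v|$ is {\bf transverse} if $u$ and $v$ both contain a transit and, for every $z\in E_u\cap D_v$,
\begin{itemize}
\item[-] there are $y^\pm\in D_v\setminus E_u$ with $y^-\preceq z\preceq y^+$,
\item[-] there are $z^\pm\in E_u\setminus D_v$ with $z^-\le z\le z^+$.
\end{itemize}
\end{defi}

\begin{prop}\label{trans}
For every $L\ge1$ there is a finite set $\V\subset\W_{2L}$ of transverse words such that $\wt(\W_{2L}\setminus\V)\le13Z_Le^{-sL}$.
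\end{prop}

\begin{proof}
Suppose that $y^-$ does not exist for some $z\in E_u\cap D_v$. This means that $\{y\in D_v\colon y\preceq z\}\subset E_u$. We claim that $v$ determines $u$ among such words. Indeed, let $\tilde u$ and $\tilde z$ have the same property for the same $v$, and let $y=(\min(\alpha,\tilde\alpha),\max(\varphi,\tilde\varphi))$. If $z,\tilde z$ are $\preceq$-comparable then $y$ is one of them. If they are $\le$-comparable then $y\in\square(z,\tilde z)\subset D_v$. In both cases $y\in D_v$, $y\preceq z$ and $y\preceq\tilde z$. So $y\in E_u\cap E_{\tilde u}$, and $u=\tilde u$.

The cases of $y^+$ and $z^\pm$ are symmetric. Together the four cases have weight at most $4Z_Le^{-sL}$. At most four words in $\W_L$ have no transit, so the words $uv$ with no transit in one half have weight at most $8Z_Le^{-sL}$. Finally $Z_{2L}<\infty$, so we can keep finitely many transverse words and discard a weight of at most $Z_Le^{-sL}$.
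\end{proof}

Given $L$ and $\V$, call a word {\bf bad} if it is singular of radius at least $L$, or if it belongs to $\W_{2L}\setminus\V$. An admissible word is {\bf covered} if each of its positions lies in a bad subword.

\begin{prop}\label{cov}
If $L$ is large, there is $C$ such that the covered words of length $N$ have weight at most $Ce^{-sN/16}$.
\end{prop}

\begin{proof}
By the last two propositions, the bad words of length $N$ have weight at most $C_1e^{-sN/4}$, where $C_1$ does not depend on $L$. Put
$$S_0=\sum_{m\ge0}Z_me^{-sm/16},\qquad S_1=\sum_{N\ge2L}C_1e^{-sN/4}e^{3sN/16},$$
and choose $L$ so that $S_0S_1<1$.

Take a minimal cover of a covered word by bad subwords, and list them from left to right. Those with odd index are disjoint, and so are those with even index. So the word can be written as $w_0b_1w_1\dots b_qw_q$, where the $b_i$ are bad and their total length $N_1$ is at least the total length $N_0$ of the $w_i$. Then $N=N_0+N_1\le3N_1-N_0$. Consequently
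$$\sum_{w\text{ covered}}e^{s|w|/16}e^{-s\tau(w)}\le\sum_{q\ge1}S_0^{q+1}S_1^q<\infty.$$
\end{proof}

From now on $L$ and $\V$ are fixed.

\section{Product structure}

\subsection{Blocks}
A {\bf block} is an admissible word $x_{[-L,n+L)}$, with $n\ge1$, such that
\begin{itemize}
\item[(B1)] its {\it source} $x_{[-L,L)}$ and its {\it target} $x_{[n-L,n+L)}$ belong to $\V$,
\item[(B2)] for $0\le k<n$, the window at $k$ of radius $\max(L,\min(k,n-k))$ is not singular.
\end{itemize}
The windows in (B2) lie inside the block. The {\it duration of the block} is $\tau(x_{[0,n)})$. If the target of one block is the source of another, we {\it glue} them by overlapping these $2L$ letters.

\begin{prop}\label{glue}
The word obtained by gluing two blocks is a block.
\end{prop}

\begin{proof}
Write the blocks as $x_{[-n'-L,L)}$ and $x_{[-L,n+L)}$. Gluing does not decrease the radii in (B2), so we only need to show that the new word is admissible. Put
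$$E=E_{[-L,0)},\quad D=D_{[0,L)},\quad E'=E_{[-n'-L,0)},\quad D'=D_{[0,n+L)}.$$
We must prove that $E'\cap D'\ne\emptyset$. We check the hypotheses of Lemma \ref{meet}.

The second block is admissible, so there is $y\in E\cap D'$. Its target is transverse, so there is $q\in D_{[n,n+L)}\setminus E_{[n-L,n)}$ with $q\preceq F^ny$. By Lemma \ref{conn} the set
$$X=D_{[n,n+L)}\cap\square(q,F^ny)$$
is connected. The open set $E_{[-L,n)}$ contains $F^ny$ and does not contain $q$. So there is a sequence $q_i\in X\cap E_{[-L,n)}$ that converges to a point $q_*\in X\setminus E_{[-L,n)}$.

Let $y_i=F^{-n}q_i\in E\cap D'$. By (B2), for each $0\le k<n$ the points $F^ky_i$ stay in a compact subset of $D_{x_k}$. Hence a subsequence of $(y_i)$ converges to a point $y_*\in D_{[0,n)}$ with $F^ny_*=q_*$. Since $q_*\in D_{[n,n+L)}$ we have $y_*\in D'$. Since $q_*\notin E_{[-L,n)}$ we have $y_*\notin E$. Moreover $q_*\preceq F^ny$. So $y_*\preceq y$ if $F^{-n}$ preserves $\preceq$ on $E_{[0,n)}$, and $y_*\succeq y$ if it reverses it. If we start with $q\succeq F^ny$, we get a point of $D'\setminus E$ on the other side of $y$. This proves hypothesis i.

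Hypothesis ii is proved in the same way with time reversed. One uses the source of the first block and its property (B2), and exchanges the two kinds of cells and the two orders.
\end{proof}

\subsection{The graph}
An {\bf edge} is a block that is not obtained by gluing two blocks. Every block is obtained by gluing edges. The edges form a directed graph on the finite vertex set $\V$. We remove the edges that lie on no bi-infinite path. The duration of an edge or of a finite path $e$ is denoted by $\tau(e)$.

An integer $j$ is a {\bf cut} of $x\in\Sigma$ if $x_{[j-L,j+L)}\in\V$ and $j$ lies in no singular window of radius at least $L$. The second condition says that for every $k$ the window at $k$ of radius $\max(L,|k-j|)$ is not singular. Note that
\begin{itemize}
\item[-] a position that is not a cut lies in a bad subword of $x$,
\item[-] if $i<j$ are cuts then $x_{[i-L,j+L)}$ is a block.
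\end{itemize}

\begin{prop}\label{graph}
The following holds.
\begin{itemize}
\item[A.] Gluing the edges of a bi-infinite path gives the itinerary of a regular point. Its cuts are exactly the places where the edges were glued.
\item[B.] Every $x\in\Sigma$ whose cuts are unbounded in both directions is obtained in this way.
\item[C.] $\sum_{e\text{ edge}}e^{-s\tau(e)}<\infty$.
\item[D.] If $\nu\in\mathcal E$ and $H(\nu)>s$, then the cuts of $\nu$-almost every $x$ are unbounded in both directions.
\end{itemize}
\end{prop}

\begin{proof}
Let $x$ be obtained by gluing blocks at the places $\dots<t_0<t_1<\cdots$. Proposition \ref{glue} gives $x\in\Sigma$. If $t_i\le k<t_{i+1}$ then $\min(k-t_i,t_{i+1}-k)\le|k-t_j|$ for every $j$. So by (B2) every $t_j$ is a cut. If the blocks are edges there are no other cuts, since another cut would split an edge. Choose $z_N\in E_{[-N,0)}\cap D_{[0,N)}$. By (B2), for each $k$ the points $F^kz_N$ with $N$ large stay in a compact subset of $D_{x_k}$. So a limit point of $(z_N)$ has itinerary $x$. This proves A.

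In the situation of B, consecutive cuts bound blocks. These blocks are edges, because splitting one of them would produce a new cut, by the previous paragraph.

For C, extend an edge $x_{[-L,n+L)}$ to a bi-infinite path. Each $j$ with $0<j<n$ is not a cut. So either $x_{[j-L,j+L)}$ is bad, or $j$ lies in a singular window of radius at least $L$, which cannot contain $0$ or $n$. In both cases $j$ lies in a bad subword of the edge. So the edge has the form $w_1w_2w_3$, where $w_2$ is covered or empty and $|w_1|,|w_3|\le L+1$. These words have finite total weight by Proposition \ref{cov}. Since $\V$ is finite, $\tau(w_1w_2w_3)$ exceeds the duration of the edge by a bounded amount.

For D, let $\mathcal T_N$ be the set of words in $\W_{2N+1}$ that have a covered subword of length $N$. Then
$$\wt(\mathcal T_N)\le C(N+2)e^{s(N+1)/32}e^{-sN/16},$$
which is summable. Suppose that $x$ has no cut, and choose for each $|j|\le n$ a bad subword containing $j$. Their union is a covered word of some length $N>n$ that contains the position $0$. So $x_{[-N,N]}\in\mathcal T_N$ for infinitely many $N$. By Lemma \ref{ent}.A almost every $x$ has a cut, and D follows from Poincar\'e recurrence.
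\end{proof}

\section{Connecting the vertices}\label{connect}

A {\it loop} at $c\in\V$ is a nonempty path from $c$ to $c$ that does not visit $c$ in between. The vertex $c$ is {\bf rich} if it has at least two loops. Sequences of loops at $c$ that are infinite to the left give sequences of letters $x_{(-\infty,0)}$, which we call {\it pasts at $c$}. {\it Futures at $c$} are defined in the same way. By Proposition \ref{graph}.A, each pair made of a past and a future at $c$ is the itinerary of a regular point, and different sequences of loops give different itineraries. So a rich vertex has uncountably many pasts and futures.

\begin{lemma}\label{arc}
Suppose that the itineraries of $z\ne\tilde z$ consist of the same past at $c$ and of two futures at $c$. Then $z$ and $\tilde z$ are the endpoints of an arc that is a chain and all of whose points have this past. The symmetric statement, with $\preceq$, holds for a common future.
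\end{lemma}

\begin{proof}
Let $x$ be the itinerary of $z$. Its past contains infinitely many transits. By Proposition \ref{geo}.C, two different points with this past are not $\preceq$-comparable. So the points with this past form a chain. In particular $\square(z,\tilde z)\subset D_{[0,L)}$.

The sets $X_n=E_{[-n,0)}\cap\square(z,\tilde z)$ are connected and decreasing. So $X=\bigcap_n\overline{X_n}$ is compact and connected. Let $y\in X$ and write $y=\lim y_n$ with $y_n\in X_n$. Since $0$ is a cut, each $k<0$ has a nonsingular window inside $(-\infty,L)$. So for large $n$ the points $F^ky_n$ stay in a compact subset of $D_{x_k}$. It follows that $y$ has the same past as $z$. Hence $X$ is a chain, and $\alpha+\varphi$ maps it homeomorphically onto an interval.
\end{proof}

Two different pasts and two different futures at $c$ give four points joined by four arcs. Opposite arcs are disjoint. Adjacent arcs meet only at their common endpoint, since the itinerary determines the point. So the arcs form a Jordan curve, which bounds a closed disc $\Delta\subset R$. We call $\Delta$ a {\it quadrilateral at $c$}. Let $\partial^u\Delta$ be the union of the two arcs with constant past, and $\partial^s\Delta$ the union of the other two.

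\begin{prop}\label{irr}
If $c$ and $c'$ are rich then there is a path from $c$ to $c'$. The durations of the loops at a rich vertex have greatest common divisor $1$.
\end{prop}

\begin{proof}
Call two one-sided sequences {\it equivalent} if they coincide after deleting finitely many letters from each. Every equivalence class is countable.

Let $\lambda\ne\lambda'$ be loops at $c$, and let $\mathcal O$ be the periodic orbit given by repeating $\lambda$. Let $\Delta$ be a quadrilateral at $c$ with futures $\lambda\lambda\lambda\dots$ and $\lambda'\lambda\lambda\dots$. By Proposition \ref{geo}.E, only countably many orbits meet $\partial^u\Delta$ and hit a junction. So there is a quadrilateral $\Delta'$ at $c'$ such that
\begin{itemize}
\item[-] its pasts are not equivalent to $\dots\lambda\lambda$ or to the pasts of $\Delta$,
\item[-] its futures are not equivalent to $\lambda\lambda\dots$, and are not the future of any point on those countably many orbits.
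\end{itemize}

\noindent{\it Claim A. For every large $n$ there is a regular point $z\in\partial^u\Delta$ with $T^nz\in\partial^s\Delta'$.}

By Theorem \ref{bun} we have $\mu_0(T^n\Delta\cap\Delta')\to\mu_0(\Delta)\mu_0(\Delta')$. This limit is positive and smaller than both $\mu_0(\Delta)$ and $\mu_0(\Delta')$. So for large $n$ the closed discs $T^n\Delta$ and $\Delta'$ are neither disjoint nor nested. The annulus $M$ embeds in the plane, so by the Jordan curve theorem their boundaries meet.

By our choices the compact set $\partial\Delta'\subset R$ is disjoint from $\mathcal O$. By (\ref{diam}), the points of $T^n(\partial^s\Delta)\cap R$ approach $\mathcal O$ uniformly. So $T^n(\partial^s\Delta)$ misses $\partial\Delta'$ for large $n$. Also $T^n(\partial^u\Delta)$ misses $\partial^u\Delta'$, because the pasts are not equivalent. Hence $T^n(\partial^u\Delta)$ meets $\partial^s\Delta'$. By the choice of the futures of $\Delta'$, an intersection point has a regular orbit.

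\medskip
\noindent{\it Claim B. For every large $n$ there is a path from $c$ to $c'$ whose duration is $n$ plus a sum of durations of loops at $c$ and at $c'$.}

Let $x$ be the itinerary of the point $z$ of Claim A, and write $T^nz=F^Nz$. Choose a place $t\le-L$ where two loops of the past are glued, and a place $t'\ge N+L$ where two loops of the future are glued. By (\ref{diam}), each of the finitely many $k\in[t,t')$ has a nonsingular window, since $F^kz$ lies in the open set $D_{x_k}$. Now choose places $t_1<t$ and $t_1'>t'$ of the same kind, so far away that all these windows lie in $[t_1,t_1']$. The words $x_{[t_1-L,t+L)}$ and $x_{[t'-L,t_1'+L)}$ are blocks. It follows that $x_{[t_1-L,t_1'+L)}$ satisfies (B2). So it is a block from $c$ to $c'$, and splitting it into edges gives the path.

\medskip
This proves the first statement. Taking $c'=c$ in Claim B, we see that a common divisor of the durations of the loops at $c$ divides every large $n$.
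\end{proof}

\section{The measure of maximal entropy}\label{model}

Let $\Lambda_c$ be the set of loops at $c$, and let $\Theta_c(\zeta)=\sum_{\lambda\in\Lambda_c}\zeta^{\tau(\lambda)}$. By Proposition \ref{graph}.A, different finite sequences of loops at $c$ give different admissible words $x_{[0,n)}$. So $\sum_k\Theta_c(e^{-t})^k<\infty$ for $t>h$, and therefore $\Theta_c(e^{-h})\le1$.

\begin{proof}[Proof of Theorem \ref{main1}]
Lemma \ref{ent}.B and the ergodic decomposition give the upper bound. The same lemma gives $\nu\in\mathcal E$ with $H(\nu)=h$. By Proposition \ref{graph} it is carried by itineraries of regular points. So a measure of maximal entropy exists.

Let $\nu\in\mathcal E$ be any measure with $H(\nu)=h$. Almost every $x$ comes from a path, so some vertex $c$ is visited with positive frequency. Inducing on these visits we obtain a stationary process with values in $\Lambda_c$, which determines $\nu$. Let $(q_\lambda)$ be its one-dimensional distribution and let $\bar\tau=\sum q_\lambda\tau(\lambda)<\infty$. The process has entropy $h\bar\tau>0$, so $c$ is rich. By Jensen's inequality
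$$h\bar\tau\le-\sum_\lambda q_\lambda\log q_\lambda\le h\bar\tau+\log\Theta_c(e^{-h})\le h\bar\tau.$$
So equality holds throughout. This means that the loops are independent and that
\begin{equation}\label{q}
q_\lambda=e^{-h\tau(\lambda)},\qquad\Theta_c(e^{-h})=1.
\end{equation}
In particular every loop at $c$ occurs. By Proposition \ref{irr}, $\nu$ then visits every rich vertex with positive frequency. So we may take for $c$ a rich vertex fixed in advance, and then (\ref{q}) determines $\nu$. There is thus only one ergodic measure of maximal entropy. By the ergodic decomposition there is only one measure of maximal entropy, $\mu$.

Record at each collision the current loop and the time elapsed since it began. This identifies $(T,\mu)$ with an irreducible stationary Markov chain with countably many states. The chain is aperiodic by Proposition \ref{irr}. Such chains are Bernoulli \cite{FO,Or}.
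\end{proof}

From now on we fix a rich vertex $c$ and write $\Lambda=\Lambda_c$ and $\Theta=\Theta_c$. Let $\V_0$ be the set of vertices other than $c$ that lie on a loop at $c$. Let $A(\zeta)$ be the matrix indexed by $\V_0$ whose $(i,j)$ entry is the sum of $\zeta^{\tau(e)}$ over the edges $e$ from $i$ to $j$.

\begin{lemma}\label{tail}
There is $\zeta_0>e^{-h}$ such that $A(\zeta_0)$ has spectral radius less than $1$, $\Theta$ is holomorphic near the disc $|\zeta|\le\zeta_0$, and the only zero of $1-\Theta$ in this disc is a simple zero at $e^{-h}$.
\end{lemma}

\begin{proof}
By Proposition \ref{graph}.C, all sums over edges converge for $|\zeta|\le e^{-s}$, and $e^{-s}>e^{-h}$. The paths inside $\V_0$ from $i$ to $j$ become distinct loops at $c$ when we add a fixed beginning and a fixed end. So $\sum_kA(e^{-h})^k$ converges, and $A(e^{-h})$ has spectral radius less than $1$. This remains true for slightly larger $\zeta$. A loop is either one edge, or a path inside $\V_0$ with an edge added at each end. So $\Theta$ converges beyond $e^{-h}$. By (\ref{q}) and Proposition \ref{irr}, the only solution of $\Theta(\zeta)=1$ with $|\zeta|\le e^{-h}$ is $e^{-h}$. Finally $\Theta'(e^{-h})>0$.
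\end{proof}

\subsection{The model}
Define
\begin{align*}
I^-&=\{(\dots,\omega_{-2},\omega_{-1})\colon\omega_i\in\Lambda\},\\
I^+&=\{(j;\omega_0,\omega_1,\dots)\colon\omega_i\in\Lambda,\ 0\le j<\tau(\omega_0)\},
\end{align*}
with the product topologies, and let $I=I^-\times I^+$. The map $\hat T$ replaces $j$ by $j+1$ if $j<\tau(\omega_0)-1$. Otherwise it shifts the sequence $\omega$ and resets $j$ to $0$. Let $m_-$ be the product of copies of $(q_\lambda)$. Let $m_+$ give to the cylinder $P=[j;\lambda_0,\dots,\lambda_n]$ the mass $q_{\lambda_0}\cdots q_{\lambda_n}/\bar\tau$. We call $n$ the {\it level} of $P$ and put $\tau(P)=\sum_i\tau(\lambda_i)$.

Let $z(\omega)\in R$ be the point given by the path $\omega$, and put $\pi(\omega,j)=T^jz(\omega)$. Then $\pi\circ\hat T=T\circ\pi$, and $\pi$ is injective by Proposition \ref{graph}.A. The proof of Theorem \ref{main1} shows that $\pi_*(m_-\times m_+)=\mu$.

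\begin{lemma}\label{hold}
There are $C$ and $\vartheta\in(0,1)$ with the following property. If two points of $I$ have the same $j$ and the same $\omega_i$ for $|i|\le n$, then their images under $\pi$ are at distance at most $C\tau(\omega_0)^3\vartheta^n$.
\end{lemma}

\begin{proof}
Each cut has a transit among the $L$ letters before it and among the $L$ letters after it. So the common part of the two itineraries has at least $n/L$ transits on each side of the loop $\omega_0$. By (\ref{diam}), corresponding collisions with the caps during $\omega_0$ are at $\rho$-distance at most $6(1+\kappa)^{-n/L}$. A run of slides that follows a letter of $\omega_0$ has length at most $\tau(\omega_0)+L$. Now apply Proposition \ref{geo}.F.
\end{proof}

\section{Banach spaces}\label{banach}

We adapt the construction of \cite{MS}. Our alphabet is infinite, and the past does not contract while an orbit runs through a loop. To allow for this we use a redundant family of atoms, with positive unstable atoms as in \cite{Sm}, and we put the elapsed time $j$ into their normalization.

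Fix $\gamma\in(0,1]$ and let $\theta=\vartheta^\gamma$. By Lemma \ref{tail} there is $\delta\in(0,1)$ such that
\begin{equation}\label{delta}
\sum_\lambda q_\lambda e^{3\delta\tau(\lambda)}<\infty\qquad\text{and}\qquad W:=\sum_\lambda q_\lambda e^{2\delta\tau(\lambda)}<\theta^{-1}.
\end{equation}

\subsection{Atoms}
For a cylinder $P=[j;\lambda_0,\dots,\lambda_n]$, let $m_P$ be the normalized restriction of $m_+$ to $P$. The {\bf unstable atom} of $P$ is
$$\mathsf a_P=e^{-\delta(2\tau(P)-j)}m_P.$$
For a cylinder $J=[\lambda_{-n},\dots,\lambda_{-1}]\subset I^-$, put $|J|=n$ and let $m_J$ be the normalized restriction of $m_-$ to $J$. If $n\ge1$, let $J'$ be obtained from $J$ by deleting $\lambda_{-n}$. The {\bf stable atoms} are
$$\mathsf b_{I^-}=m_-,\qquad\mathsf b_J=\delta^{-1}\theta^{-|J|}(m_J-m_{J'})\quad\text{for }|J|\ge1.$$

\subsection{The space $B^-\otimes B^+$}
A {\bf test function} is a bounded continuous function $g$ on $I$ such that
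$$|g|_*=\sup_{J,P}\Big|\int g\,d(\mathsf b_J\times\mathsf a_P)\Big|<\infty.$$
Constants and indicators of products of cylinders are test functions. The space $B=B^-\otimes B^+$ consists of the functionals on test functions that can be written as
$$\psi=\sum_{J,P}c_{J,P}\,\mathsf b_J\times\mathsf a_P,\qquad\sum_{J,P}|c_{J,P}|<\infty.$$
The norm $\|\psi\|_B$ is the infimum of the last sum over all representations. So $B$ is the quotient of the space $\ell^1$ of coefficients by a closed subspace. It is a Banach space, and $|\langle\psi,g\rangle|\le|g|_*\|\psi\|_B$.

\subsection{Evaluation on observables}
\begin{proof}[Proof of Theorem \ref{main2}.C]
The mass of $\mathsf a_P$ is at most $e^{-\delta\tau(\lambda_0)}$. If $|J|\ge1$, the probabilities $m_J$ and $m_{J'}$ are both carried by $J'$. So by Lemma \ref{hold}
$$\Big|\int g\circ\pi\,d(\mathsf b_J\times\mathsf a_P)\Big|\le\delta^{-1}\theta^{-|J|}\cdot C\|g\|_{C^\gamma}\tau(\lambda_0)^3\theta^{|J|-1}\cdot e^{-\delta\tau(\lambda_0)}\le C'\|g\|_{C^\gamma}.$$
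For $J=I^-$ the integral is at most $\sup|g|$. Thus $|g\circ\pi|_*\le C\|g\|_{C^\gamma}$.
\end{proof}

\subsection{Measures that belong to the space}
\begin{proof}[Proof of Theorem \ref{main2}.B]
For any Borel probability $\nu'$ on $I^-$ we have
$$\sum_{|J|=n}\nu'(J)m_J=\mathsf b_{I^-}+\sum_{1\le|J|\le n}\delta\theta^{|J|}\nu'(J)\,\mathsf b_J.$$
The left side converges weakly to $\nu'$. The coefficients on the right have sum at most $(1-\theta)^{-1}$. So $\nu'\times m_P\in B$ and
\begin{equation}\label{nu}
\|\nu'\times m_P\|_B\le(1-\theta)^{-1}e^{2\delta\tau(P)}.
\end{equation}
On each rectangle $J\times P$ with $|J|=n$ and $P$ of level $n$, let $f_n$ be the value of $f\circ\pi$ at some point of that rectangle. Put $f_{-1}=0$. Then $f_n\to f\circ\pi$ pointwise and boundedly. By Lemma \ref{hold}, $f_n-f_{n-1}$ is a constant of modulus at most $C\|f\|_{C^\gamma}\tau(\lambda_0)^3\theta^n$ on each of these rectangles. Apply (\ref{nu}) to the normalized restrictions of $\nu$ to the cylinders $J$. We get
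\begin{align*}
\|(f_n-f_{n-1})(\nu\times m_+)\|_B&\le C\|f\|_{C^\gamma}\theta^n\sum_{P\text{ of level }n}m_+(P)\tau(\lambda_0)^3e^{2\delta\tau(P)}\\
&\le C\|f\|_{C^\gamma}(\theta W)^n\sum_\lambda q_\lambda\tau(\lambda)^4e^{2\delta\tau(\lambda)}.
\end{align*}
This is summable in $n$ by (\ref{delta}).
\end{proof}

\section{The transfer operator}

\subsection{Action on atoms}
Appending a loop $\lambda$ to the past sends $m_J$ to $m_{J\lambda}$. So it sends
\begin{equation}\label{app}
\mathsf b_J\mapsto\theta\,\mathsf b_{J\lambda}\quad\text{if }|J|\ge1,\qquad\mathsf b_{I^-}\mapsto\mathsf b_{I^-}+\delta\theta\,\mathsf b_{[\lambda]}.
\end{equation}
The normalized restriction of $m_+$ to $\{j=0\}$ is
$$m_0=\sum_\lambda q_\lambda e^{2\delta\tau(\lambda)}\mathsf a_{[0;\lambda]},$$
and its coefficients have sum $W$. Put $\mathbf v=\mathsf b_{I^-}\times m_0$. We now compute $\hat T_*(\mathsf b_J\times\mathsf a_P)$ for $P=[j;\lambda_0,\dots,\lambda_n]$. Write $r=e^{-\delta(\tau(\lambda_0)+1)}\le e^{-2\delta}$.

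\medskip
\noindent{\it Case I. $j<\tau(\lambda_0)-1$.} The image is $e^{-\delta}\,\mathsf b_J\times\mathsf a_{[j+1;\lambda_0,\dots,\lambda_n]}$.

\medskip
\noindent{\it Case II. $j=\tau(\lambda_0)-1$ and $n\ge1$.} The unstable factor becomes $r\,\mathsf a_{[0;\lambda_1,\dots,\lambda_n]}$, and the stable factor is given by (\ref{app}). The coefficients have sum at most $(1+\delta)r\le e^{-\delta}$.

\medskip
\noindent{\it Case III. $j=\tau(\lambda_0)-1$, $n=0$ and $|J|\ge1$.} The image is $r\theta\,\mathsf b_{J\lambda_0}\times m_0$. The coefficients have sum at most $\theta W$.

\medskip
\noindent{\it Case IV. $j=\tau(\lambda_0)-1$, $n=0$ and $J=I^-$.} The image is $r\mathbf v+r\delta\theta\,\mathsf b_{[\lambda_0]}\times m_0$. The coefficients of the second term have sum at most $\theta W$.

\medskip
These expansions converge in total variation. They show that $g\circ\hat T$ is a test function whenever $g$ is. So $\langle\LL\psi,g\rangle=\langle\psi,g\circ\hat T\rangle$ defines a bounded operator on $B$. The same expansions define a lift of $\LL$ to $\ell^1$, of the form
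$$\tilde\LL=\LL_0+\phi(\cdot)\,\mathbf v,\qquad\|\LL_0\|\le\max(e^{-\delta},\theta W)<1.$$
Here the functional $\phi$ equals $r$ on the atoms of Case IV and vanishes on all other atoms.

\subsection{The spectral gap}
\begin{proof}[Proof of Theorem \ref{main2}.A]
We first compute $\phi(\LL_0^{k-1}\mathbf v)$. The term of $\mathbf v$ indexed by $\lambda$ is in Case I for $\tau(\lambda)-1$ steps, and then in Case IV. After that $\LL_0$ only produces atoms with $|J|\ge1$, on which $\phi$ vanishes. So
$$\phi(\LL_0^{k-1}\mathbf v)=\sum_{\tau(\lambda)=k}q_\lambda e^{2\delta k}e^{-\delta(k-1)}e^{-\delta(k+1)}=\sum_{\tau(\lambda)=k}q_\lambda.$$
The operator $\mathcal R(\zeta)=(1-\zeta\LL_0)^{-1}$ is holomorphic on a disc of radius greater than $1$. By the last formula and (\ref{q}) we have $\zeta\phi(\mathcal R(\zeta)\mathbf v)=\Theta(e^{-h}\zeta)$. Hence
$$(1-\zeta\tilde\LL)^{-1}=\mathcal R(\zeta)+\frac{\zeta\,\phi(\mathcal R(\zeta)\,\cdot\,)}{1-\Theta(e^{-h}\zeta)}\,\mathcal R(\zeta)\mathbf v.$$
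By Lemma \ref{tail}, the right side is holomorphic on a disc of radius greater than $1$, except for a simple pole at $\zeta=1$ with residue of rank one. By Cauchy's estimates, $\tilde\LL^n$ converges exponentially fast in norm to an operator of rank one. So $\LL^n$ converges exponentially fast to an operator $\Pi$ on $B$ of rank at most one. The measure $m_-\times m_+$ belongs to $B$ and is fixed by $\LL$, so it spans the image of $\Pi$. Since $\langle\LL\psi,1\rangle=\langle\psi,1\rangle$, we conclude that $\Pi\psi=\langle\psi,1\rangle\,m_-\times m_+$.
\end{proof}

\section{Exponential decay of correlations and Periodic orbits}

\begin{proof}[Proof of Theorem \ref{main3}]
Apply Theorem \ref{main2}.A to $\psi=(f\circ\pi)(\nu\times m_+)$ and evaluate on $g\circ\pi$. The choice $\nu=m_-$ gives the statement for $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
An orbit in $\Per_n$ has at most $n$ points. Its itinerary $x$ is the repetition of a word of duration $n$, and this word determines the orbit. Let $N$ be the length of this word.

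\medskip
\noindent{\it Case 1. $x$ has no cut.} If $N\ge4L+4$, we claim that $x$ has a covered subword with length in $[N/2,N]$. If some bad subword is longer than $N/2$ then it is singular, and a smaller window with the same center will do. Otherwise start from any bad subword and repeatedly add a bad subword containing the next position to the right. The length grows by at most $N/2$ at each step, and the claim follows.

So we can choose the repeated word to begin with a covered word of length at least $N/2$. By Proposition \ref{cov}, all these words together have weight at most
$$\sum_{N<4L+4}Z_N+C\sum_N\ \sum_{N/2\le N'\le N}e^{-sN'/16}e^{s(N-N')/32}<\infty.$$
So this case contributes $O(ne^{sn})$ points.

\medskip
\noindent{\it Case 2. $x$ has cuts, and its path avoids $c$.} By Lemma \ref{tail} there are $O(\zeta_0^{-n})$ closed paths of duration $n$ inside $\V_0$. By Proposition \ref{irr}, a vertex outside $\V_0\cup\{c\}$ is not rich, so it is visited by at most one periodic orbit. This case contributes $O(n\zeta_0^{-n}+1)$ points.

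\medskip
\noindent{\it Case 3. The path of $x$ visits $c$.} These points are the images under $\pi$ of the fixed points of $\hat T^n$. Let $U_k$ be the number of finite sequences of loops with total duration $k$, so that $\sum_kU_k\zeta^k=1/(1-\Theta(\zeta))$. The number of fixed points of $\hat T^n$ is $\sum_\lambda\tau(\lambda)U_{n-\tau(\lambda)}$. This is the coefficient of $\zeta^n$ in $\zeta\Theta'(\zeta)/(1-\Theta(\zeta))$. By Lemma \ref{tail} it equals $e^{hn}+O(\zeta_0^{-n})$.

\medskip
This proves the asymptotic formula. Lemma \ref{tail} also gives $U_k\sim e^{hk}/\bar\tau$. Consider a rectangle $J\times P$ whose loops have total duration $t$. For $n\ge t$ it contains exactly $U_{n-t}$ fixed points of $\hat T^n$, and
$$e^{-hn}U_{n-t}\to e^{-ht}/\bar\tau=m_-(J)m_+(P).$$
Every open subset of $I$ is a countable disjoint union of such rectangles. So the uniform probabilities on the fixed points of $\hat T^n$ converge weakly to $m_-\times m_+$. Since $\pi$ is continuous and Cases 1 and 2 are negligible, the theorem follows.
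\end{proof}

\section*{Appendix: Proof of Proposition \ref{geo}}

By central symmetry we may start on the right cap. Put $\beta=\alpha+\varphi$ and $p=\sin\varphi$. The outgoing velocity is $-(\cos\beta,\sin\beta)$. The outgoing ray meets the full circle of the cap again at the angle $\alpha+2\varphi+\pi$.

If $\pm(\alpha+2\varphi)>\pi/2$, this second point is on the cap. This gives two slides. Their domains are triangles contained in $\{\pm\varphi>0\}$, and on them $\tau=1$ and
\begin{equation}\label{slide}
F(\alpha,\varphi)=(\alpha+2\varphi\mp\pi,\varphi).\tag{A.1}
\end{equation}
If $|\alpha+2\varphi|=\pi/2$, the ray hits a junction. What remains is the parallelogram
$$\Omega=\{|\alpha|<\pi/2,\ |\alpha+2\varphi|<\pi/2\}=\{|\beta|+|\varphi|<\pi/2\},$$
on which $|p|<\cos\beta$. A ray from $\Omega$ crosses the vertical diameter of the right cap at the height $-y$, where $y=p/\cos\beta\in(-1,1)$.

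Unfold the table by reflections in the walls. The ray reaches the abscissa $-\ell$ at the height $-(y+2\ell\tan\beta)$. It hits a junction if this is an odd integer. Otherwise there is $k\in\mathbb Z$ with $y'=y+2\ell\tan\beta-2k\in(-1,1)$. Then the ray hits the copy of the left cap centered at $(-\ell,-2k)$, after $|k|$ collisions with the walls. Let $D_k$ be the corresponding subset of $\Omega$. It is open and connected, because $(y,y')$ maps it homeomorphically onto $(-1,1)^2$. On it $\tau=|k|+1$.

The number $p$ is the signed distance from the ray to the center $(\ell,0)$. Moving the center to $(-\ell,-2k)$ we obtain $F(\alpha,\varphi)=(-1)^k(\alpha',\varphi')$ on $D_k$, where
\begin{equation}\label{transit}
\sin\varphi'=p+g_k(\beta),\qquad\alpha'=\beta+\varphi',\qquad g_k(\beta)=2\ell\sin\beta-2k\cos\beta.\tag{A.2}
\end{equation}
On $D_k$ the angle $\beta$ lies in the interval $H_k=\{|\beta|<\pi/2\colon|\ell\tan\beta-k|<1\}$. There $k\sin\beta\ge0$, so
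\begin{equation}\label{der}
g_k'(\beta)=2\ell\cos\beta+2|k||\sin\beta|\ge\kappa\quad\text{on }H_k,\tag{A.3}
\end{equation}
where $\kappa>0$ depends only on $\ell$.

The time reversal $\iota(\alpha,\varphi)=(\alpha,-\varphi)$ exchanges the two orders and satisfies $\iota F\iota=F^{-1}$. So $\iota F$ is a continuous involution of $\Dom F$, and it permutes the components. Statements about $F^{-1}$ and $E_a$ therefore follow from statements about $F$ and $D_a$.

\begin{proof}[Proof of A]
We have just listed the letters. During consecutive slides $\varphi$ is constant, and $\alpha$ changes by a fixed nonzero amount at each step.
\end{proof}

\begin{proof}[Proof of B and C]
For slides these follow from (\ref{slide}). Let $z\le\tilde z$ lie in $D_k$. Then $\tilde\beta-\beta\ge\rho(z,\tilde z)$. By (\ref{transit}) and (\ref{der}),
$$\sin\tilde\varphi'-\sin\varphi'\ge\kappa\rho(z,\tilde z),\qquad\tilde\alpha'-\alpha'\ge\rho(z,\tilde z).$$
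This gives monotonicity and expansion.

For odd $j$ put $G_j=p+2\ell\sin\beta-j\cos\beta$. Then $D_k=\Omega\cap\{G_{2k-1}>0>G_{2k+1}\}$. At a zero of $G_j$ in $\Omega$ we have $|2\ell\tan\beta-j|<1$. Hence $j\sin\beta>0$ and $2\ell\cos\beta+j\sin\beta>0$ there. So on a segment of $\Omega$ that is increasing for $\le$, the function $G_j$ has positive derivative at each of its zeros. It therefore vanishes at most once on the segment, and then goes from negative to positive values. Since $\Omega$ is convex and $\le$-convex, $D_k$ is $\le$-convex.
\end{proof}

\begin{proof}[Proof of D]
By B, a subset of $D_a$ contained in a horizontal or vertical line is neutral. Moreover $\iota F$ maps neutral sets to neutral sets. For a slide, let $K$ be a slightly smaller closed triangle with parallel sides. One side is horizontal, one is vertical, and the third has a vertical image.

For $D_k$, let $K$ be the set where $|\alpha|$, $|\alpha+2\varphi|$, $|\alpha'|$ and $|\alpha'-2\varphi'|$ are all at most $\pi/2-\varepsilon$. Equivalently, $|\beta|+|\varphi|$ and $|\beta|+|\varphi'|$ are at most $\pi/2-\varepsilon$. These sets are compact and they exhaust $D_k$ as $\varepsilon\to0$. The boundary of $K$ lies in eight level sets. By time reversal we only need to consider those of $\alpha$, which are vertical, and those of $\alpha+2\varphi$. By the symmetry $(\alpha,\varphi,k)\mapsto(-\alpha,-\varphi,-k)$ it is enough to treat
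$$\Gamma=\{z\in D_k\colon\alpha+2\varphi=\pi/2-\varepsilon\}.$$
This set is totally ordered by $\preceq$, according to the value of $\beta$. On it $\sin\varphi'=\cos(\beta+\varepsilon)+g_k(\beta)$. It suffices to show that $g_k'(\beta)>\sin(\beta+\varepsilon)$ on an interval containing all the values of $\beta$ on $\Gamma$. Indeed $\varphi'$ and $\alpha'$ then increase with $\beta$.

If $k\ne0$ then $g_k'(\beta)\ge|\sin\beta|+\min(2\ell,1)$ on $H_k$, which is enough for small $\varepsilon$. If $k=0$, the inequality $\sin\varphi'<\cos\beta$ gives $2\ell\sin\beta<\varepsilon$ on $\Gamma$. On the subinterval of $H_0$ where this holds, $\sin(\beta+\varepsilon)\le\varepsilon/(2\ell)+\varepsilon<\kappa$ for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of E]
In each square, $R\setminus\Dom F$ is the union of the two segments $\alpha+2\varphi=\pm\pi/2$ and of the sets $\Omega\cap\{G_j=0\}$. By the proof of B, none of these countably many sets contains two different $\le$-comparable points. So each of them meets a chain at most once. If $\Gamma$ is a chain, then $F^{|w|}(\Gamma\cap D_w)$ is a chain for each of the countably many words $w$. This gives the first statement.

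Now take two consecutive collisions of an orbit at junctions. If there is no collision with a cap between them, the unfolded trajectory is a segment between two points of a countable set. Otherwise the first collision with a cap lies in $\iota(R\setminus\Dom F)$. This set is a countable union of chains, so the first statement applies.
\end{proof}

\begin{proof}[Proof of F]
We have $d(z,\tilde z)\le C\rho(z,\tilde z)^{1/2}$. So we only need to consider the collisions with the walls, for $z,\tilde z\in D_k$ with $k\ne0$. The angles at these collisions are $\pm(\pi/2-|\beta|)$. Their horizontal distances $t\in(0,2\ell)$ from the diameter of the right cap satisfy $t\sin\beta=j\cos\beta-p$, with $j$ odd and $|j|<2|k|$. Hence
$$|t-\tilde t|\,|\sin\beta|\le C|k|\,d(z,\tilde z).$$
It remains to show that $1/|\sin\beta|\le C(m+1)^2$. If $|k|\ge2$ then $|\tan\beta|>1/\ell$. So by symmetry we may assume that $k=1$ and that $\beta>0$ is small. By (\ref{transit}),
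$$\sin\varphi'<-\cos\beta+2\ell\sin\beta\le-1+C\beta.$$
So $\varphi'+\pi/2$ and $\alpha'+\pi/2$ are $O(\sqrt\beta)$. The orbit thus enters the cap within $O(\sqrt\beta)$ of one end. By (\ref{slide}) it then moves towards the other end in steps of size $\pi+2\varphi'=O(\sqrt\beta)$. Therefore $m+1\ge\beta^{-1/2}/C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} A. B\"acker and N. Chernov. Generating partitions for two-dimensional hyperbolic maps. {\it Nonlinearity} 11 (1998), 79--87.

\bibitem{BD} V. Baladi and M. F. Demers. On the measure of maximal entropy for finite horizon Sinai billiard maps. {\it J. Amer. Math. Soc.} 33 (2020), 381--449.

\bibitem{BG} P. B\'alint and S. Gou\"ezel. Limit theorems in the stadium billiard. {\it Comm. Math. Phys.} 263 (2006), 461--512.

\bibitem{BK} O. Biham and M. Kvale. Unstable periodic orbits in the stadium billiard. {\it Phys. Rev. A} 46 (1992), 6334--6339.

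\bibitem{BKL} M. Blank, G. Keller and C. Liverani. Ruelle--Perron--Frobenius spectrum for Anosov maps. {\it Nonlinearity} 15 (2002), 1905--1973.

\bibitem{Bo} R. Bowen. {\it Equilibrium states and the ergodic theory of Anosov diffeomorphisms}. Lecture Notes in Math. 470, Springer, 1975.

\bibitem{Bu} L. A. Bunimovich. On the ergodic properties of nowhere dispersing billiards. {\it Comm. Math. Phys.} 65 (1979), 295--312.

\bibitem{Bz1} J. Buzzi. Subshifts of quasi-finite type. {\it Invent. Math.} 159 (2005), 369--406.

\bibitem{Bz2} J. Buzzi. Maximal entropy measures for piecewise affine surface homeomorphisms. {\it Ergodic Theory Dynam. Systems} 29 (2009), 1723--1763.

\bibitem{BCS1} J. Buzzi, S. Crovisier and O. Sarig. Measures of maximal entropy for surface diffeomorphisms. {\it Ann. of Math.} 195 (2022), 421--508.

\bibitem{BCS2} J. Buzzi, S. Crovisier and O. Sarig. Strong positive recurrence and exponential mixing for diffeomorphisms. arXiv:2501.07455.

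\bibitem{Ca} J. Carrand. A direct proof of the existence of MME for finite horizon Sinai billiards. arXiv:2403.13626.

\bibitem{CM} N. Chernov and R. Markarian. {\it Chaotic billiards}. Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem{CZ} N. Chernov and H.-K. Zhang. Improved estimates for correlations in billiards. {\it Comm. Math. Phys.} 277 (2008), 305--321.

\bibitem{CT} J. \v{C}in\v{c} and S. Troubetzkoy. An upper bound on topological entropy of the Bunimovich stadium billiard map. {\it J. Stat. Phys.} 190 (2023).

\bibitem{CD} V. Climenhaga and J. Day. Every finite horizon Sinai billiard map has a unique measure of maximal entropy. arXiv:2604.25881.

\bibitem{DK} M. F. Demers and A. Korepanov. Rates of mixing for the measure of maximal entropy of dispersing billiard maps. arXiv:2204.04684.

\bibitem{DL} M. F. Demers and C. Liverani. Recent progress in the application of transfer operators to dispersing billiards. arXiv:2606.10155.

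\bibitem{FO} N. A. Friedman and D. S. Ornstein. On isomorphism of weak Bernoulli transformations. {\it Adv. Math.} 5 (1970), 365--394.

\bibitem{Ho} F. Hofbauer. On intrinsic ergodicity of piecewise monotonic transformations with positive entropy. {\it Israel J. Math.} 34 (1979), 213--237.

\bibitem{LT} G. Liao and Y. Tong. Periodic orbit asymptotics and dynamical zeta functions for smooth surface diffeomorphisms. arXiv:2611.30294.

\bibitem{LM} Y. Lima and C. Matheus. Symbolic dynamics for non-uniformly hyperbolic surface maps with discontinuities. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018), 1--38.

\bibitem{MS} M. Marra and D. Smania. Anisotropic spaces for the bilateral shift. {\it J. Dynam. Differential Equations}, doi:10.1007/s10884-025-10474-y. arXiv:2411.15050.

\bibitem{MZ} M. Misiurewicz and H.-K. Zhang. Topological entropy of Bunimovich stadium billiards. {\it Pure Appl. Funct. Anal.} 6 (2021), 221--229.

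\bibitem{Or} D. S. Ornstein. {\it Ergodic theory, randomness, and dynamical systems}. Yale University Press, 1974.

\bibitem{Sm} D. Smania. Besov-ish spaces through atomic decomposition. {\it Anal. PDE} 15 (2022), 123--174.

\bibitem{Wo} M. Wojtkowski. Principles for the design of billiards with nonvanishing Lyapunov exponents. {\it Comm. Math. Phys.} 105 (1986), 391--414.

\bibitem{Yo} L.-S. Young. Statistical properties of dynamical systems with some hyperbolicity. {\it Ann. of Math.} 147 (1998), 585--650.

\end{thebibliography}

\end{document}
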